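# Huber's minimax bias theorem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huber proved in 1964 that, on the real line, the median has the smallest worst-case bias under $\varepsilon$-contamination. We solve the same problem in $\mathbb R^d$. For every spherical unimodal distribution with one-dimensional marginal $F$, the minimax bias is exactly $F^{-1}\big(1/(2(1-\varepsilon))\big)$, whatever the dimension. It is attained for all $F$ and all $\varepsilon<1/2$ by a single new multivariate median, which has no tuning parameter. Earlier dimension-free estimators lose a factor $\sqrt2$ or $2$. In the Gaussian case, the error on a corrupted sample of size $n$ is at most the minimax bias plus $O(\sqrt{(d+\log(1/\delta))/n})$ with probability $1-\delta$. Moreover, a polynomial-time algorithm comes within any fixed distance of the minimax bias with $O(d)$ observations. We also find the exact minimax bias of linear regression, for any known design distribution and in any norm.

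**MSC2020:** Primary 62F35; secondary 62C20, 62H12.
**Keywords:** robust statistics, minimax bias, multivariate median, mean estimation.

## 1 Introduction

When part of a dataset is corrupted, the error of an estimator does not vanish as the sample grows. What remains is a bias, and on large samples it dominates the error. A basic question of robust statistics is how small this bias can be made.

Suppose that the data follow $Q=(1-\varepsilon)P_\mu+\varepsilon H$, where $P_\mu$ is a known distribution shifted by an unknown $\mu$ and $H$ is arbitrary. On the line, for symmetric unimodal noise with distribution function $F$, Huber [13] showed that the best possible worst-case bias is
$$b_F(\varepsilon)=F^{-1}\Big(\frac1{2(1-\varepsilon)}\Big).\tag{1}$$
The median attains it without knowing $F$ or $\varepsilon$. The lower bound compares two values of $\mu$ that can produce the same $Q$. It remains valid in $\mathbb R^d$, and in many other models, see He and Simpson [12].

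In $\mathbb R^d$, the known upper bounds do not match (1). Mathieu [18] showed that M-estimators with a bounded radial score, although fast and accurate on heavy-tailed data, have a bias of order at least $\varepsilon\sqrt d$ at the standard Gaussian. See also [12], and [14] for the geometric median. Other estimators remove the dimension but lose a constant factor.

- Tukey's median has the optimal rate [2], but its bias is $F^{-1}\big((1+\varepsilon)/(2(1-\varepsilon))\big)$ [3]. This is about twice (1) for small $\varepsilon$, and is infinite from $\varepsilon=1/3$ on (see also [20]).
- The projection median [1] and minimum distance estimators [8, 12] also lose a factor of about two.
- The centers compatible with $Q$ form a set of diameter at most $2b_F(\varepsilon)$. By Jung's theorem, the center of its smallest enclosing ball has bias at most $\sqrt2\,b_F(\varepsilon)$. This argument is used by Diakonikolas et al. [6].

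To our knowledge, the exact value was not known in any dimension $d\ge2$. There was reason to doubt that it is (1): when only the covariance is bounded and the adversary may replace points, Gupta, Hopkins and Price [11] proved that Jung's factor cannot be avoided.

In this article, we show that in Huber's model the dimension costs nothing. For spherical unimodal noise and every $d$,
$$\inf_T\ \sup_{\mu,H}\ \big\|T\big((1-\varepsilon)P_\mu+\varepsilon H\big)-\mu\big\|=b_F(\varepsilon).$$

In Section 3, we build the estimator. The usual median compares the masses of half-lines to $1/2$. Ours compares the masses of certain wedges, intersections of two half-spaces, to their solid angles. The key fact is geometric: whenever several candidate centers are too far apart, two or three of them already require more than the total available mass. In the Gaussian case and in the limit $\varepsilon\to0$, our bound corresponds to Linhart's theorem [15] that segments minimize the mean width for a given circumradius.

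In Section 4, we prove that this *wedge median* has bias (1). In Section 5, we bound its deviations on a corrupted sample. Since three candidates suffice, the sets involved have VC dimension $O(d)$, and the sampling error has the parametric order. We also show that the one-dimensional value is *not* attainable when the adversary may delete points.

In Section 6, we turn to linear regression. There, minimax estimators were known within particular classes [17], and projection estimators come within a factor of about two of the lower bound [16]. We prove that the two-point lower bound is exact for any known design.

Finally, in Section 7, we ask whether the exact constant has a computational price. For Gaussian data, efficient algorithms with error $O(\varepsilon)$ are known [6, 7]. We give a deterministic algorithm with error at most $b_F(\varepsilon)+\eta$. It uses $C_\eta d$ observations and $C_\eta n^2d^2$ operations, for any fixed $\eta>0$ and any $\varepsilon$ bounded away from $1/2$.

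## 2 Setting and Notations

### 2.1 Setting

**Assumption 1.** The noise $Z\in\mathbb R^d$ has a density $p(x)=h(\|x\|)$, where $h$ is non-increasing.

We write $P_\mu$ for the law of $\mu+Z$, and $F$ for the distribution function of $\langle Z,u\rangle$, which is the same for all unit vectors $u$. The density of $F$ is even and non-increasing on $\mathbb R_+$. Hence $F(0)=1/2$, $F$ is concave on $\mathbb R_+$, and $F$ is strictly increasing there as long as it is less than $1$. We denote by $F^{-1}$ its inverse on $[1/2,1)$, and set $F^{-1}=+\infty$ on $[1,\infty)$. No moment is assumed.

For $\varepsilon\in[0,1/2)$, the contamination neighborhood of $P_\mu$ and the maximum bias of a functional $T$ are
$$\mathcal N_\varepsilon(\mu)=\{Q\text{ probability}:\ Q\ge(1-\varepsilon)P_\mu\},\qquad B(T,\varepsilon)=\sup_\mu\sup_{Q\in\mathcal N_\varepsilon(\mu)}\|T(Q)-\mu\|.$$
For finite samples, we use the following model.

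**Assumption 2.** There is a fixed $m\ge(1-\varepsilon)n$ such that $X_1,\dots,X_n$ consists of $m$ independent draws from $P_\mu$ and of $n-m$ outliers. An adversary chooses the outliers and the order of the sample after seeing the $m$ inliers.

An i.i.d. sample from $Q\in\mathcal N_\varepsilon(\mu)$ is of this form conditionally on its number of outliers.

### 2.2 Notations

The set $\mathcal I$ indexes the inliers. The empirical distributions of the inliers and of the whole sample are $\widehat P$ and $\widehat Q$, so that $\widehat Q\ge(1-\varepsilon)\widehat P$. We write $Pf$ for $\int f\,dP$. The norm $\|\cdot\|$ is Euclidean, $\bar B(z,r)$ is a closed ball, and $\Phi$ is the standard normal distribution function.

## 3 Wedges and a multivariate median

For unit vectors $a_1,a_2$ with $c=\langle a_1,a_2\rangle\ge0$, we define the wedge $W$ and its solid angle $\sigma(W)$ by
$$W=\{x:\langle x,a_1\rangle>0,\ \langle x,a_2\rangle>0\},\qquad \sigma(W)=\frac12-\frac{\arccos c}{2\pi}\in\Big[\frac14,\frac12\Big].$$
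Under Assumption 1, $\mathbb P(Z\in W)=\sigma(W)$.

**Definition 1.** Let $u$ be a unit vector and $\alpha_j=\langle u,a_j\rangle$. The wedge $W$ *faces* $u$ if
$$\alpha_1\ge c\,\alpha_2,\qquad \alpha_2\ge c\,\alpha_1,\qquad \alpha_1+\alpha_2\ge4\sigma(W).$$

These conditions imply $\alpha_1,\alpha_2\in[0,1]$. For example, the half-space given by $a_1=a_2=u$ faces $u$. When the noise is shifted along $u$, the mass of this half-space is multiplied by $2F(r)$. The first lemma says that every wedge facing $u$ gains at least as much.

**Lemma 1.** Under Assumption 1, if $W$ faces $u$ and $r\ge0$, then $\mathbb P(ru+Z\in W)\ge2F(r)\,\sigma(W)$.

The second lemma says that there are enough such wedges to fill the space.

**Lemma 2.** Suppose that finitely many balls $\bar B(z_i,r_i)$ have no common point. Then there exist a point $\theta$, a set $I$ of two or three indices, and disjoint wedges $(W_i)_{i\in I}$ such that

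- $\|z_i-\theta\|>r_i$ for all $i\in I$;
- $W_i$ faces $(z_i-\theta)/\|z_i-\theta\|$ for all $i\in I$;
- $\sum_{i\in I}\sigma(W_i)=1$.

The lemmas are proved in Sections C.1 and C.2. They suggest the following construction.

**Definition 2.** A probability $Q$ *pulls $\theta$ towards* $z\ne\theta$ if $Q(\theta+W)>\sigma(W)$ for every wedge $W$ facing $(z-\theta)/\|z-\theta\|$. With $\inf\emptyset=\infty$, let
$$\varrho_Q(z)=\inf\{r\ge0:\ Q\text{ pulls every }\theta\notin\bar B(z,r)\text{ towards }z\}.$$
The *wedge medians* of $Q$ are the points of
$$\mathcal M(Q)=\bigcap_{z\in\mathbb R^d}\bar B\big(z,\varrho_Q(z)\big).$$

The definition involves neither $F$ nor $\varepsilon$. It is equivariant under translations, dilations and orthogonal maps.

**Theorem 1.** For every probability $Q$ on $\mathbb R^d$, the set $\mathcal M(Q)$ is non-empty, closed and convex. If $d=1$, it is the set of medians of $Q$.

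The proof is in Section A.1. For an arbitrary $Q$ the set may be large. We now show that it is small near the model, so that any of its points can serve as an estimator.

## 4 Bias of the wedge median and lower bound

The main result of the article is the following.

**Theorem 2.** Suppose that Assumption 1 holds, and let $d\ge1$ and $\varepsilon\in[0,1/2)$.

1. If $Q\in\mathcal N_\varepsilon(\mu)$, then $\mathcal M(Q)\subset\bar B(\mu,b_F(\varepsilon))$.
2. Every functional $T$ satisfies $B(T,\varepsilon)\ge b_F(\varepsilon)$, even if $T$ depends on $F$ and $\varepsilon$.

Hence every functional with $T(Q)\in\mathcal M(Q)$ for all $Q$ has minimax bias, simultaneously for all $\varepsilon<1/2$ and all distributions satisfying Assumption 1.

The proof is in Section A.2. The second point is Huber's argument, and the first is new. The lower bound holds along every direction. Therefore the wedge median is also minimax for any other norm $N$, with bias $b_F(\varepsilon)\sup_{\|v\|=1}N(v)$. After a linear change of variables, this covers unimodal elliptical distributions whose shape matrix is known.

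**Example: Cauchy noise.** For the standard multivariate Cauchy law, the minimax bias is $\tan\big(\frac{\pi\varepsilon}{2(1-\varepsilon)}\big)$.

**Example: Gaussian noise.** For $Z\sim\mathcal N(0,I_d)$, the minimax bias is $b_\Phi(\varepsilon)=\sqrt{\pi/2}\,\varepsilon+O(\varepsilon^2)$. The table compares it with the earlier bounds for $d\ge2$.

| $\varepsilon$ | 0.05 | 0.1 | 0.2 | 0.3 | 0.4 |
|---|---|---|---|---|---|
| Wedge median (minimax) | 0.066 | 0.140 | 0.319 | 0.566 | 0.967 |
| Dimension-free Jung bound | 0.093 | 0.198 | 0.451 | 0.800 | 1.368 |
| Tukey's median | 0.132 | 0.282 | 0.674 | 1.465 | $\infty$ |

## 5 Concentration in corrupted datasets

**Theorem 3.** Suppose that Assumptions 1 and 2 hold. There is a numerical constant $C$ such that, for all $t>0$, with probability at least $1-e^{-t}$, every $\widehat\mu\in\mathcal M(\widehat Q)$ satisfies
$$\|\widehat\mu-\mu\|\le F^{-1}\left(\frac1{2(1-\varepsilon)}+C\sqrt{\frac{d+t}n}\right).$$

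The proof is in Section A.3. The same estimator works for all confidence levels. Since $\Phi^{-1}$ is Lipschitz on compact subsets of $[1/2,1)$, we obtain the following.

**Corollary 1.** Let $Z\sim\mathcal N(0,I_d)$ and $\bar\varepsilon<1/2$. There is $C=C(\bar\varepsilon)$ such that, if $\varepsilon\le\bar\varepsilon$ and $n\ge C(d+t)$, then with probability at least $1-e^{-t}$,
$$\|\widehat\mu-\mu\|\le b_\Phi(\varepsilon)+C\sqrt{(d+t)/n}.$$

In [18], the adversary may also *replace* a fraction $\varepsilon$ of the points. At the population level, $Q$ is then any distribution within total variation distance $\varepsilon$ of $P_\mu$. In dimension one, the median then has bias $\Phi^{-1}(1/2+\varepsilon)\sim\sqrt{2\pi}\,\varepsilon$ at the Gaussian. The wedge median remains dimension-free in this model, but no estimator keeps the one-dimensional constant.

**Proposition 1.** Suppose that Assumption 1 holds.

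1. If at most $\varepsilon n$ points of an i.i.d. sample from $P_\mu$ are replaced, Theorem 3 holds with $1/2+2\varepsilon$ in place of $1/(2(1-\varepsilon))$.
2. If $Z\sim\mathcal N(0,I_d)$ and $d\ge2$, the minimax bias over total variation neighborhoods is at least $(2/\sqrt3-o(1))\sqrt{2\pi}\,\varepsilon$ as $\varepsilon\to0$.

The proof is in Appendix B.

## 6 Minimax bias in linear regression

In this section, $P_\beta$ is the law of $(x,y)$, where $y=\langle x,\beta\rangle+e$. The design $x$ has an arbitrary known law on $\mathbb R^d$. The noise $e$ is independent of $x$ and has a known density $g$, even and non-increasing on $\mathbb R_+$, with distribution function $G$. The contamination may affect both $x$ and $y$. Define
$$K_\varepsilon=\big\{z\in\mathbb R^d:\ 2(1-\varepsilon)\,\mathbb E\,G(|\langle x,z\rangle|)\le1\big\}.$$

**Theorem 4.** Let $\varepsilon\in[0,1/2)$. If $K_\varepsilon$ is bounded, there is a functional $T$ such that $T(Q)-\beta\in K_\varepsilon$ whenever $Q\ge(1-\varepsilon)P_\beta$. In all cases, and for every norm $N$,
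$$\inf_T\ \sup_\beta\ \sup_{Q\ge(1-\varepsilon)P_\beta}N\big(T(Q)-\beta\big)=\sup_{z\in K_\varepsilon}N(z).$$

The proof is in Section A.4. For instance, if $x\sim\mathcal N(0,I_d)$ and $e\sim\mathcal N(0,1)$, then $2\,\mathbb EG(|\langle x,z\rangle|)=1+\frac2\pi\arctan\|z\|$. The Euclidean minimax bias is then $\tan\big(\frac{\pi\varepsilon}{2(1-\varepsilon)}\big)$ in every dimension. Unlike the wedge median, this functional depends on $\varepsilon$ and on the model.

## 7 Minimax bias in polynomial time

### 7.1 Algorithm and convergence

We return to the location model, with $Z\sim\mathcal N(0,I_d)$. We count operations on real numbers. An eigendecomposition costs $O(d^3)$, and a convex problem whose size does not depend on $n$ or $d$ costs a constant.

**Theorem 5.** Let $\bar\varepsilon<1/2$ and $\eta>0$. There exist $C=C(\bar\varepsilon,\eta)$ and a deterministic algorithm with the following property. If Assumption 2 holds for some unknown $\varepsilon\le\bar\varepsilon$ and if $n\ge C(d+t)$, then with probability at least $1-e^{-t}$ the algorithm uses at most $Cn^2d^2$ operations and returns $\widehat\mu$ with
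$$\|\widehat\mu-\mu\|\le b_\Phi(\varepsilon)+\eta.$$

The algorithm finds a subspace of bounded dimension and computes a version of the wedge median in it. Filtering and the reduction to a small subspace come from [5, 6]. Growing a subspace by testing low moments in the cells of a partition has been used for multi-index models [4].

The new point is that the component of $\mu$ outside the subspace need not be small. To hide a component of length $\delta$ there, the adversary must spend part of the contamination. This reduces the error inside the subspace by at least $\delta$.

**Constants.** We fix the following in order. They depend only on $\bar\varepsilon$ and $\eta$.

- $\zeta\in(0,1/30]$ is such that $\Phi^{-1}\big(\frac{1+30\zeta}{2(1-\varepsilon)}\big)+\zeta\le b_\Phi(\varepsilon)+\eta$ for all $\varepsilon\le\bar\varepsilon$.
- $K_0=4+4/(1/2-\bar\varepsilon)$ and $R=\sqrt{8(4K_0+2)}$.
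- With $\psi(s)=(1+s)^2/2$ and $\xi\sim\mathcal N(0,1)$, the number $L\ge1$ satisfies $\mathbb E(\psi(s+\xi)-L)_+\le\zeta$ for all $|s|\le R$. We set $\gamma=\zeta/L$.
- The integer $J$ satisfies $(R+\sqrt{2+4R^2})\sqrt J+R^2+1\le\gamma\zeta J$.

For $j<J$ and $\nu\in\mathbb R^j$, write $N_\nu=\mathcal N(\nu,I_j)$. Let $\mathcal G_j$ be a finite $\zeta$-net of $\bar B(0,R)\subset\mathbb R^j$, contained in this ball. Take a cube whose $N_\nu$-mass is at least $1-\zeta/2$ for all $\|\nu\|\le R$, and partition it into cubes of diameter at most $\zeta/4$. Let $\mathcal V_j$ be the finite family of unions of these small cubes. For $j=0$, the space is a single point, which is the only cube.

**Weights.** For $w\in[0,1]^n$, let $\Lambda_wf=\frac1n\sum_iw_if(X_i)$. To *filter with scores* $s_i\ge0$ is to replace each non-zero $w_i$ by $w_i(1-s_i/s_{\max})$, where $s_{\max}=\max\{s_i:w_i>0\}$.

**(A) Centering.** Start with all weights equal to $1$, and let $\bar X_w$ denote the weighted mean. While $\frac1n\sum_iw_i(X_i-\bar X_w)(X_i-\bar X_w)^T$ has a unit eigenvector $v$ with eigenvalue above $4K_0$, filter with the scores $(\langle v,X_i\rangle-m_v)^2$. Here $m_v$ is a median of all $n$ projections $\langle v,X_i\rangle$. Then take $\bar X_w$ as the new origin and reset the weights to $1$.

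**(B) Growing a subspace.** Start with $j=0$. Given orthonormal vectors $v_1,\dots,v_j$, let $\Pi x=(\langle v_i,x\rangle)_{i\le j}$. Search for a set $V\in\mathcal V_j$, a function $q(s)=s$ or $q(s)=s^2-1$, and a unit vector $v$ orthogonal to $v_1,\dots,v_j$ such that
$$\Lambda_wf>\zeta,\qquad\text{where }f(x)=\mathbf 1_V(\Pi x)\,q(\langle v,x\rangle).$$

- If there is none, go to (C).
- Otherwise set $v_{j+1}=v$ and $f_{j+1}=f$, increase $j$, and search again.
- When $j$ reaches $J$, filter with the scores $|f_1(X_i)+\dots+f_J(X_i)|$, and restart (B) from $j=0$ with the new weights.

**(C) Median in the subspace.** Write $\Lambda_w(V)=\Lambda_w(\mathbf 1_V\circ\Pi)$. For $\nu\in\mathcal G_j$, let $r(\nu)$ be the smallest $r\ge0$ such that
$$\Lambda_w(V)\ge\frac{1+30\zeta}{2\Phi(r)}N_\nu(V)-7\zeta\qquad\text{for all }V\in\mathcal V_j,\tag{2}$$
with $r(\nu)=\infty$ if there is none. Find $\theta\in\bigcap_\nu\bar B(\nu,r(\nu))$ and return $\widehat\mu=\sum_{i\le j}\theta_iv_i$.

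Theorem 5 is proved in Section A.5.

### 7.2 Discussion

The exponents of $n$ and $d$ do not depend on $\eta$, but the constant $C(\bar\varepsilon,\eta)$ is far too large for practical use. Theorem 5 only shows that the exact constant creates no barrier in the dimension. Our results also require the shape of the noise to be known. We do not know the exact minimax bias when the shape matrix is unknown, nor under total variation contamination for $d\ge2$.

## Appendix A. Proof of Theorems

### A.1 Proof of Theorem 1

**Step 1.** Any finitely many balls $\bar B(z_i,\varrho_Q(z_i))$ of finite radius have a common point.

*Proof.* Otherwise, take $\theta$, $I$ and $(W_i)$ from Lemma 2. Since $\|z_i-\theta\|>\varrho_Q(z_i)$, the measure $Q$ pulls $\theta$ towards $z_i$ for each $i\in I$. The wedges are disjoint, so
$$1\ge\sum_{i\in I}Q(\theta+W_i)>\sum_{i\in I}\sigma(W_i)=1,$$
a contradiction.

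**Step 2.** $\mathcal M(Q)$ is non-empty, closed and convex.

*Proof.* If all radii are infinite, $\mathcal M(Q)=\mathbb R^d$. Otherwise it is an intersection of compact convex sets which, by Step 1, have the finite intersection property.

**Step 3.** If $d=1$, then $\mathcal M(Q)$ is the interval of medians $[m_-,m_+]$.

*Proof.* The only wedge facing $u=\pm1$ is the half-line in direction $u$. So $\theta$ is pulled to the right if and only if $\theta<m_-$, and to the left if and only if $\theta>m_+$. Thus $\varrho_Q(z)=\max(z-m_-,m_+-z)$. Each ball contains $[m_-,m_+]$, and the ball centered at its midpoint equals it. ∎

### A.2 Proof of Theorem 2

Write $b=b_F(\varepsilon)$.

**Step 1.** If $Q\in\mathcal N_\varepsilon(\mu)$, then $\varrho_Q(\mu)\le b$. This gives the first point.

*Proof.* Let $\mu-\theta=ru$ with $\|u\|=1$ and $r>b$, and let $W$ face $u$. By Lemma 1,
$$Q(\theta+W)\ge(1-\varepsilon)\,\mathbb P(ru+Z\in W)\ge2(1-\varepsilon)F(r)\,\sigma(W)>\sigma(W).$$

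**Step 2.** For every unit vector $u$, the neighborhoods $\mathcal N_\varepsilon(bu)$ and $\mathcal N_\varepsilon(-bu)$ intersect. This gives the second point.

*Proof.* Consider the function $(1-\varepsilon)\max\big(p(x-bu),p(x+bu)\big)$. As $h$ is non-increasing, the first term attains the maximum on $\{\langle x,u\rangle\ge0\}$ and the second on the complement. The integral is therefore $2(1-\varepsilon)F(b)=1$. This is the density of some $Q$ in both neighborhoods, and $T(Q)$ is at distance at least $b$ from $bu$ or from $-bu$. ∎

### A.3 Proof of Theorem 3

**Step 1.** With probability at least $1-e^{-t}$, we have $\widehat P(\theta+W)\ge P_\mu(\theta+W)-\Delta$ for all $\theta$ and all wedges $W$, where $\Delta=C'\sqrt{(d+t)/n}$ and $C'$ is numerical.

*Proof.* By (T2) in Appendix D, intersections of two half-spaces have VC dimension $O(d)$. Apply (T1) and use $m\ge n/2$.

**Step 2.** On this event, $\varrho_{\widehat Q}(\mu)\le F^{-1}\big(\frac1{2(1-\varepsilon)}+2\Delta\big)$.

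*Proof.* Let $\mu-\theta=ru$ with $r$ above this bound, and let $W$ face $u$. By Lemma 1 and $\sigma(W)\ge1/4$,
$$\widehat Q(\theta+W)\ge(1-\varepsilon)\big(2F(r)\sigma(W)-\Delta\big)\ge(1-\varepsilon)\big(2F(r)-4\Delta\big)\sigma(W)>\sigma(W).$$
The theorem follows because $\mathcal M(\widehat Q)\subset\bar B(\mu,\varrho_{\widehat Q}(\mu))$. ∎

### A.4 Proof of Theorem 4

The set $K_\varepsilon$ is symmetric, and it is closed by dominated convergence. Given $Q$, let $S=\{\beta:Q\ge(1-\varepsilon)P_\beta\}$.

**Step 1.** If $\lambda$ is a probability vector and $\sum_i\lambda_ia_i=0$, then
$$\int\max_ig(y-a_i)\,dy\ge2\sum_i\lambda_iG(|a_i|).$$

*Proof.* Let $\ell=\max_ia_i-\min_ia_i$. Use the largest $a_i$ to the right of the midrange and the smallest to its left. This bounds the integral below by $2G(\ell/2)$. A variable whose range has length $\ell$ has variance at most $\ell^2/4$, so $\sum_i\lambda_i|a_i|\le\ell/2$. Conclude because $G$ is non-decreasing and concave on $\mathbb R_+$.

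**Step 2.** If $\beta_1,\dots,\beta_k\in S$, every $\theta=\sum_i\lambda_i\beta_i$ in their convex hull belongs to some $\beta_i+K_\varepsilon$.

*Proof.* Partition the sample space according to which density $g(y-\langle x,\beta_i\rangle)$ is largest. Since $Q\ge(1-\varepsilon)P_{\beta_i}$ on each part, Step 1 with $a_i=\langle x,\beta_i-\theta\rangle$ gives
$$1\ge(1-\varepsilon)\,\mathbb E\int\max_ig(y-\langle x,\beta_i\rangle)\,dy\ge\sum_i\lambda_i\,2(1-\varepsilon)\,\mathbb EG(|\langle x,\beta_i-\theta\rangle|).$$
So $\beta_i-\theta\in K_\varepsilon$ for some $i$.

**Step 3.** If $K_\varepsilon$ is bounded, the required functional exists.

*Proof.* If $S\ne\emptyset$, Step 2 and (T4) show that $\bigcap_{\beta\in S}(\beta+K_\varepsilon)\ne\emptyset$. Take $T(Q)$ in this set. If $S=\emptyset$, take $T(Q)=0$.

**Step 4.** Every functional has bias at least $N(z)$, for each $z\in K_\varepsilon$.

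*Proof.* By unimodality, the measure $(1-\varepsilon)\max(P_z,P_{-z})$ has mass $2(1-\varepsilon)\mathbb EG(|\langle x,z\rangle|)\le1$. Complete it to a probability $Q$, which is compatible with both $z$ and $-z$. Then use $N(T(Q)-z)+N(T(Q)+z)\ge2N(z)$. ∎

### A.5 Proof of Theorem 5

We use two lemmas, proved in Sections C.3 and C.4. The first is the usual analysis of filtering.

**Lemma 3.** Start from unit weights and let $\gamma_0>0$. Suppose that every filtering step satisfies $\sum_iw_is_i>0$ and $\sum_{i\in\mathcal I}s_i\le\gamma_0\sum_iw_is_i$. Then there are at most $n$ steps, and $\sum_{i\in\mathcal I}(1-w_i)\le\gamma_0n$ throughout.

**Lemma 4.** Fix $J,R,\zeta$ and a finite list of functions $\varphi:\mathbb R^j\to\mathbb R$ with $j\le J$. Suppose that each is a polynomial of degree at most two on each of finitely many semialgebraic pieces. There is $C$ such that, if $m\ge C(d+t)$, then with probability at least $1-e^{-t}$ we have $|\widehat Pf-P_\mu f|\le\zeta$ for all
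$$f(x)=\varphi(\langle v_1,x-z\rangle,\dots,\langle v_j,x-z\rangle),$$
where $\varphi$ is in the list, the $v_i$ are unit vectors and $\|z-\mu\|\le R$.

We apply Lemma 4 to the list made of

- $y_1^2$ and $(\psi(y_1)-L)_+$;
- $\mathbf 1_V(y_1,\dots,y_j)$ and $\mathbf 1_V(y_1,\dots,y_j)\psi(y_{j+1})$, for $j<J$ and $V\in\mathcal V_j$;
- $\big|\sum_{j\le J}\mathbf 1_{V_j}(y_1,\dots,y_{j-1})q_j(y_j)\big|$, for all choices of $V_j\in\mathcal V_{j-1}$ and $q_j$ allowed in (B).

We work on the resulting event. It is uniform in $z$ and in the $v_i$, so these may depend on the data.

**Step 1.** Stage (A) makes at most $n$ filtering steps and ends with $\|\bar X_w-\mu\|\le R$.

*Proof.* For every unit $v$, we have $\frac1n\sum_{\mathcal I}\langle v,X_i-\mu\rangle^2\le2$. Each closed half-line starting at $m_v$ contains the projections of at least $(1/2-\bar\varepsilon)n$ inliers. Hence $(m_v-\langle v,\mu\rangle)^2\le2/(1/2-\bar\varepsilon)$, and the scores satisfy $\frac1n\sum_{\mathcal I}s_i\le K_0$.

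The weighted mean minimizes the weighted sum of squares, so $\frac1n\sum_iw_is_i>4K_0$ at each step. Lemma 3 applies with $\gamma_0=1/4$, and the inliers keep total weight at least $n/4$. At the end, for every unit $v$,
$$\tfrac14\langle v,\bar X_w-\mu\rangle^2\le\frac2n\sum_{i\in\mathcal I}w_i\big(\langle v,X_i-\bar X_w\rangle^2+\langle v,X_i-\mu\rangle^2\big)\le2(4K_0+2).$$

From now on we use the new origin, so that $\|\mu\|\le R$.

**Step 2.** Stage (B) makes at most $n$ filtering steps, and $\sum_{\mathcal I}(1-w_i)\le\gamma n$.

*Proof.* At a filtering step, $S=f_1+\dots+f_J$ satisfies $\Lambda_w|S|>\zeta J$. Under $P_\mu$, the coordinates $y_j=\langle v_j,x\rangle$ are independent with laws $\mathcal N(\mu_j,1)$, and $\sum_j\mu_j^2\le R^2$. The variables
$$\mathbf 1_{V_j}(y_1,\dots,y_{j-1})\big(q_j(y_j)-\mathbb Eq_j(y_j)\big)$$
are martingale differences of variance at most $2+4R^2$. Moreover $\sum_j|\mathbb Eq_j(y_j)|\le\sum_j(|\mu_j|+\mu_j^2)\le R\sqrt J+R^2$. Therefore
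$$\frac1n\sum_{i\in\mathcal I}|S(X_i)|\le P_\mu|S|+\zeta\le(R+\sqrt{2+4R^2})\sqrt J+R^2+1\le\gamma\zeta J\le\gamma\Lambda_w|S|.$$
Lemma 3 applies with $\gamma_0=\gamma$.

Consider the final vectors $v_1,\dots,v_j$, where $j<J$. Let $\nu^*=\Pi\mu$, let $\delta$ be the distance from $\mu$ to their span, and let $\kappa=(1-\varepsilon)(1+\delta)$.

**Step 3.** For all $V\in\mathcal V_j$, we have $\Lambda_w(V)\ge\kappa N_{\nu^*}(V)-6\zeta$. Moreover $\kappa\le1+30\zeta$.

*Proof.* If $\delta=0$, then $\Lambda_w(V)\ge(1-\varepsilon)N_{\nu^*}(V)-\zeta-\gamma$, which suffices. If $\delta>0$, let $v$ be the unit vector along the component of $\mu$ orthogonal to the span, and let $f(x)=\mathbf 1_V(\Pi x)\psi(\langle v,x\rangle)$. We have $\psi(s)=1+s+(s^2-1)/2$, and the search in (B) has failed. Hence
$$\Lambda_wf\le\Lambda_w(V)+3\zeta/2.$$
By independence, $P_\mu f=(1+\delta+\delta^2/2)N_{\nu^*}(V)$. By Step 2 and the choice of $L$,
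$$\frac1n\sum_{i\in\mathcal I}(1-w_i)f(X_i)\le\gamma L+\widehat P\big(\psi(\langle v,\cdot\rangle)-L\big)_+\le3\zeta.$$
Since $f\ge0$, we get $\Lambda_wf\ge(1-\varepsilon)\widehat Pf-3\zeta\ge\kappa N_{\nu^*}(V)-4\zeta$. This proves the first claim.

Taking for $V$ the whole large cube gives $1\ge\kappa(1-\zeta)-6\zeta$, whence $\kappa\le1+30\zeta$.

**Step 4.** The balls in (C) have a common point.

*Proof.* This is clear if $j=0$. Otherwise, suppose that they do not, and apply Lemma 2 to those of finite radius. We obtain $\theta$, centers $\nu_i$ and wedges $W_i$, for $i\in I$.

Let $V_i$ be the union of the small cubes contained in $\theta+W_i$. A point of $(\theta+W_i)\setminus V_i$ lies outside the large cube, or in one of two slabs of width $\zeta/4$. So, by Lemma 1,
$$N_{\nu_i}(V_i)\ge N_{\nu_i}(\theta+W_i)-\zeta\ge2\Phi(r(\nu_i))\,\sigma(W_i)-\zeta.$$
The coefficient of $N_\nu(V)$ in (2) is at most $2$. The sets $V_i$ are disjoint and $|I|\le3$, so (2) gives
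$$1\ge\sum_{i\in I}\Lambda_w(V_i)\ge(1+30\zeta)-6\zeta-21\zeta>1,$$
a contradiction.

**Step 5.** $\|\widehat\mu-\mu\|\le b_\Phi(\varepsilon)+\eta$.

*Proof.* Define $r^*$ and $b'$ by
$$2\Phi(r^*)=\frac{1+30\zeta}\kappa,\qquad2\Phi(b')=\frac{1+30\zeta}{1-\varepsilon}.$$
By Step 3 and the choice of $\zeta$, we have $0\le r^*\le b'<\infty$.

Take $\nu\in\mathcal G_j$ with $\|\nu-\nu^*\|\le\zeta$. Then $|N_\nu(V)-N_{\nu^*}(V)|\le\zeta/2$ for every $V$. As $\kappa\le2$, Step 3 shows that (2) holds with $r=r^*$. Thus $r(\nu)\le r^*$, and
$$\|\widehat\mu-\mu\|\le\|\theta-\nu^*\|+\delta\le r^*+\zeta+\delta.$$
Finally, $\Phi(b')=(1+\delta)\Phi(r^*)$ and $\Phi'\le1/2$, so
$$\frac{b'-r^*}2\ge\Phi(b')-\Phi(r^*)=\delta\,\Phi(r^*)\ge\frac\delta2.$$
Hence the error is at most $b'+\zeta\le b_\Phi(\varepsilon)+\eta$.

**Step 6.** The algorithm uses at most $Cn^2d^2$ operations.

*Proof.* For a given $V$, the search in (B) requires a weighted mean and a top eigenvector of a weighted second moment matrix, both projected on the orthogonal complement of $v_1,\dots,v_j$. This costs $O(nd^2)$, since $n\ge d$. Each of the $O(n)$ rounds of (A) and (B) needs a bounded number of such computations. Once the numbers $\Lambda_w(V)$ are computed, (C) is a convex problem of bounded size. ∎

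## Appendix B. Proof of Proposition 1

**Step 1.** The first point holds.

*Proof.* Let $\widehat P$ now denote the empirical distribution before replacement. Then $\widehat Q(A)\ge\widehat P(A)-\varepsilon$ for every set $A$. In Step 2 of Section A.3, this gives $\widehat Q(\theta+W)\ge(2F(r)-4\Delta-4\varepsilon)\sigma(W)$, which exceeds $\sigma(W)$ when $F(r)>1/2+2\varepsilon+2\Delta$.

**Step 2.** The second point holds.

*Proof.* Let $\mu_1,\mu_2,\mu_3$ form an equilateral triangle of side $\ell$ centered at $0$. Let $p_i=p(\cdot-\mu_i)$, and let $M$ be the pointwise median of $p_1,p_2,p_3$.

In $L^1$, we have $p_i=p\cdot(1+\langle\mu_i,\cdot\rangle)+O(\ell^2)$. The median of three linear forms is an odd function, so $\int M=1+O(\ell^2)$. Pointwise,
$$\sum_i|p_i-M|=\frac12\sum_{i<k}|p_i-p_k|.$$
By symmetry, it follows that
$$\int|p_i-M|=\frac12\int|p_1-p_2|=2\Phi(\ell/2)-1=\frac\ell{\sqrt{2\pi}}+O(\ell^2).$$
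So the distribution with density $M/\int M$ is within total variation distance $\ell/(2\sqrt{2\pi})+O(\ell^2)$ of each $P_{\mu_i}$. We may therefore take $\ell=(2-o(1))\sqrt{2\pi}\,\varepsilon$. Every point is at distance at least $\ell/\sqrt3$ from one of the $\mu_i$. ∎

## Appendix C. Proof of Lemmas

### C.1 Proof of Lemma 1

If $c=1$, then $\alpha_1=\alpha_2=1$ and both sides equal $F(r)$. Suppose that $c<1$. The event $\{ru+Z\in W\}$ is
$$E=\{\langle Z,a_1\rangle>-r\alpha_1,\ \langle Z,a_2\rangle>-r\alpha_2\}.$$
Let $a_1'=a_2-ca_1$ and $a_2'=a_1-ca_2$, so that $a_j'$ is non-zero and orthogonal to $a_j$. Define the half-strips
$$S_j=\{-r\alpha_j<\langle Z,a_j\rangle<0,\ \langle Z,a_j'\rangle>0\},\qquad j=1,2.$$

**Step 1.** The events $\{Z\in W\}$, $S_1$ and $S_2$ are disjoint and contained in $E$.

*Proof.* The first is contained in $E$ because $\alpha_j\ge0$. On $S_1$,
$$\langle Z,a_2\rangle>c\langle Z,a_1\rangle\ge-cr\alpha_1\ge-r\alpha_2,$$
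so $S_1\subset E$. The same holds for $S_2$. Neither meets $\{Z\in W\}$. They do not meet each other, because $a_1'+a_2'=(1-c)(a_1+a_2)$.

**Step 2.** $\mathbb P(E)\ge2F(r)\sigma(W)$.

*Proof.* Reflection in the hyperplane orthogonal to $a_j'$ preserves both $\langle Z,a_j\rangle$ and the law of $Z$. Together with the concavity of $F$, this gives
$$\mathbb P(S_j)=\tfrac12\big(F(r\alpha_j)-\tfrac12\big)\ge\tfrac{\alpha_j}2\big(F(r)-\tfrac12\big).$$
By Step 1 and $\alpha_1+\alpha_2\ge4\sigma(W)$,
$$\mathbb P(E)\ge\sigma(W)+2\sigma(W)\big(F(r)-\tfrac12\big)=2F(r)\sigma(W).\qquad∎$$

### C.2 Proof of Lemma 2

Let $\theta$ minimize the coercive convex function $\max_i(\|z_i-\theta\|-r_i)$. The minimum is positive, so every index attaining the maximum at $\theta$ satisfies $\|z_i-\theta\|>r_i$. Let $U$ be the set of unit vectors $u_i=(z_i-\theta)/\|z_i-\theta\|$ for these indices. The optimality condition is $0\in\operatorname{conv}U$.

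If $U$ contains two opposite vectors, the two corresponding half-spaces prove the lemma. Suppose that it does not.

**Step 1.** There are distinct $u_1,u_2,u_3\in U$ such that, in the triangle they form, the squares of any two sides add up to at least $4$.

*Proof.* Choose $u_1,u_2\in U$ at maximal distance. Since $0\in\operatorname{conv}U$, some $u_3\in U$ satisfies $\langle u_3,u_1+u_2\rangle\le0$. It differs from $u_1$ and $u_2$, because $1+\langle u_1,u_2\rangle>0$. Then
$$\|u_3-u_1\|^2+\|u_3-u_2\|^2=4-2\langle u_3,u_1+u_2\rangle\ge4.$$
The side $u_1u_2$ is the longest, so the other two sums are at least as large.

All sides have length at most $2$. By Step 1, the triangle therefore has no obtuse angle.

**Step 2.** If two sides of lengths $x$ and $y$ meet at an angle $A$, then $x+y\ge4(1-A/\pi)$.

*Proof.* Assume that $x\ge y$, and let $z$ be the third side.

Suppose first that $y\le1$. The vertices lie on the unit sphere, so the circumradius is at most $1$. The law of sines gives $\sin A\ge z/2$. Hence $\cos^2A\le1-z^2/4\le y^2/4$, and
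$$A\ge\frac\pi2-\arcsin\frac y2\ge\frac\pi2-\frac{\pi y}6.$$
Also $x\ge\sqrt{4-y^2}\ge2-y^2/3$. Therefore
$$x+y+\frac{4A}\pi\ge4+\frac{y-y^2}3\ge4.$$

Suppose now that $y>1$. Let $s=(x+y)/2$ and $e=(x-y)/2$. Since $x\le2\le2y$, we have $0\le e\le s/3$. The law of cosines reads
$$z^2=4s^2\sin^2(A/2)+4e^2\cos^2(A/2)\le s^2A^2+4e^2.$$
It follows that
$$4\le y^2+z^2\le s^2(1+A^2)+e(5e-2s)\le s^2(1+A^2).$$
Let $\tau=1-A/\pi\in[1/2,1]$. As $\pi^2\tau^2(1-\tau)\le4\pi^2/27<3/2\le1+\tau$, we have
$$A^2\tau^2=\pi^2\tau^2(1-\tau)^2\le1-\tau^2.$$
Thus $s\ge2/\sqrt{1+A^2}\ge2\tau$, which is the claim.

**Step 3.** The wedges $W_i=\{x:\langle x,u_i\rangle>\langle x,u_k\rangle\text{ for all }k\in\{1,2,3\}\setminus\{i\}\}$ have the required properties.

*Proof.* They are disjoint. Let $\{i,j,k\}=\{1,2,3\}$, let $\ell_{ij}=\|u_i-u_j\|$, and let $A_i$ be the angle of the triangle at $u_i$. The normals of $W_i$ are $(u_i-u_j)/\ell_{ij}$ and $(u_i-u_k)/\ell_{ik}$. With $u=u_i$, we get
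$$c=\cos A_i\ge0,\qquad\alpha_1=\frac{\ell_{ij}}2,\qquad\alpha_2=\frac{\ell_{ik}}2,\qquad\sigma(W_i)=\frac12-\frac{A_i}{2\pi}.$$
The solid angles add up to $1$ because $A_1+A_2+A_3=\pi$. Next, $\ell_{ij}-\ell_{ik}\cos A_i=\ell_{jk}\cos A_j\ge0$, so $\alpha_1\ge c\alpha_2$. Symmetrically, $\alpha_2\ge c\alpha_1$. Finally, Step 2 is exactly the inequality $\alpha_1+\alpha_2\ge4\sigma(W_i)$. ∎

### C.3 Proof of Lemma 3

Each step sets at least one non-zero weight to zero, so there are at most $n$ steps. In one step, the inliers lose weight $\sum_{\mathcal I}w_is_i/s_{\max}\le\gamma_0\sum_iw_is_i/s_{\max}$. This is $\gamma_0$ times the total weight lost in that step. The total weight lost over all steps is at most $n$. ∎

### C.4 Proof of Lemma 4

By translation, assume that $\mu=0$, and write $P=P_0$. For a unit vector $v$, let $Y_v=\langle v,x\rangle$. Fix $\zeta'>0$.

The sets $\{f>s\}$ and $\{Y_v^2>s\}$, for $s\in\mathbb R$, are described by a bounded number of polynomial inequalities of bounded degree in $O(Jd)$ parameters. By (T1), (T2) and (T3), if $m\ge C(d+t)$, then the following holds with probability at least $1-e^{-t}$: the measures $\widehat P$ and $P$ differ by at most $\zeta'$ on all these sets, and $|\widehat PY_v^2-1|\le\zeta'$ for all $v$.

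Let $T\ge1$. Integrating over $s$ gives $|(\widehat P-P)\min(Y_v^2,T)|\le T\zeta'$. Hence, with $\xi\sim\mathcal N(0,1)$,
$$\widehat P(Y_v^2-T)_+\le\mathbb E(\xi^2-T)_++(1+T)\zeta'.$$

Constant functions $f$ need no argument. For the others, there is $K$, depending only on the list and on $R$, such that $|f|\le K\sum_{i\le j}(1+Y_{v_i}^2)$. Let $\bar f$ be $f$ clipped to $[-M,M]$, where $M=KJ(1+T)$. Then
$$|f-\bar f|\le K\sum_{i\le j}(Y_{v_i}^2-T)_+,\qquad|(\widehat P-P)\bar f|\le2M\zeta'.$$
Therefore
$$|(\widehat P-P)f|\le3M\zeta'+2KJ\,\mathbb E(\xi^2-T)_+.$$
Choose $T$ large and then $\zeta'$ small, so that this is at most $\zeta$. ∎

## Appendix D. Technical tools

In (T1) and (T3), $\widehat P$ is the empirical distribution of $m$ independent draws from $P$, and $C$ is a numerical constant.

**(T1)** (VC inequality [19, Chapter 8], combined with the bounded differences inequality.) If a class of sets $\mathcal A$ has VC dimension at most $V$, then with probability at least $1-e^{-t}$,
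$$\sup_{A\in\mathcal A}|\widehat P(A)-P(A)|\le C\sqrt{(V+t)/m}.$$

**(T2)** (Goldberg and Jerrum [10].) Suppose that membership in a class of sets is given by a fixed Boolean combination of $s$ polynomial inequalities, of degree at most $k$ in $N$ real parameters. Then its VC dimension is at most $2N\log_2(8eks)$.

**(T3)** ([19, Chapter 4].) If $P=\mathcal N(0,I_d)$ and $m\ge d+t$, then with probability at least $1-e^{-t}$,
$$\sup_{\|v\|=1}\big|\widehat P\langle v,\cdot\rangle^2-1\big|\le C\sqrt{(d+t)/m}.$$

**(T4)** (Knaster–Kuratowski–Mazurkiewicz lemma, in Fan's form [9].) Let $S\subset\mathbb R^d$ be non-empty and let $(A_\beta)_{\beta\in S}$ be compact subsets of $\mathbb R^d$. If $\operatorname{conv}S'\subset\bigcup_{\beta\in S'}A_\beta$ for every finite $S'\subset S$, then $\bigcap_{\beta\in S}A_\beta\ne\emptyset$.
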